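\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{openproblem}[lemma]{Open problem}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm}{\thistheoremname}
\newenvironment{namedthm}[1]{\renewcommand{\thistheoremname}{#1}\begin{genericthm}}{\end{genericthm}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
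\newcommand{\eps}{\varepsilon}

\title[Markov codings of Weyl chamber flows]{Markov Codings of Weyl Chamber Flows and the Continued Fraction of Minkowski and Voronoi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regular continued fraction codes the geodesic flow on the modular surface by a full shift. We prove a corresponding statement for the Weyl chamber flow on the space of lattices in $\RR^d$, for every $d$. The code of an irrational lattice is its Minkowski--Voronoi continued fraction, a labelled graph of integer vectors. We show that this code is Markov: a graph that looks like such a continued fraction in each ball of a fixed radius is the continued fraction of a lattice, which is unique up to diagonal matrices.

Over every coded orbit we construct nonstationary Markov partitions of the $d$-torus with multidimensional time. Their atoms are polyhedral, and no Pisot or tiling condition is needed.

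Finally, we show that the Weyl chamber flow of every cocompact lattice in a semisimple Lie group is an almost one-to-one factor of a system defined by finitely many tiles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{symbolic coding} of a dynamical system attaches an array of symbols to each orbit. The coding is \emph{Markov} if one can decide whether an array comes from an orbit by inspecting its pieces of bounded size. Bowen \cite{Bow73} and Ratner \cite{Rat73} constructed such codings for Anosov flows. This paper is concerned with their higher rank relatives, the \emph{Weyl chamber flows}. These are the actions of a maximal split torus $A$ of a semisimple group $G$ on quotients $\Gamma\backslash G/M$. The main example is the action of the diagonal group on the space of lattices in $\RR^d$. Its time has dimension $d-1$, so we have to expect codes that are tilings rather than sequences.

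\subsection{The classical continued fraction}
Let $d=2$. If a planar lattice has no nonzero point on the axes, then its best approximations to the two axes form a chain $(v_n)_{n\in\ZZ}$ with $v_{n+1}=a_nv_n+v_{n-1}$. The partial quotients $a_n$ determine the lattice up to diagonal matrices, and \emph{every} sequence of positive integers occurs. This is the arithmetic coding of the geodesic flow on the modular surface \cite{Art24,Ser85}. Its Markov property is not automatic: the geometric code given by the standard fundamental domain does not have it \cite{KaU07}. Arnoux and Fisher \cite{AF01,AF05} completed the picture by placing a nonstationary Markov partition of the $2$-torus, made of rectangles, over each orbit.

\subsection{Generalization to higher rank}
The problem of coding the Weyl chamber flow appears in Gorodnik's list \cite[Section~6]{Gor07}, which records a suggestion of Ledrappier and Mozes to use fractal tilings. Arnoux, Berth\'e, Minervino, Steiner, and Thuswaldner name this program as a motivation for their monograph \cite[Chapter~6]{ABMST25}, which is our starting point. They build nonstationary Markov partitions of tori from Rauzy fractals, under a Pisot condition and a tiling condition. With the Brun algorithm they reach almost all codimension one splittings of $\RR^3$ and $\RR^4$. The coding of the flow itself is left open there. We are led to three problems.

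\begin{namedthm}{Problem I}
Find a continued fraction that is a Markov coding of the Weyl chamber flow on the space of lattices in $\RR^d$.
\end{namedthm}

\begin{namedthm}{Problem II}
Find Markov partitions of the $d$-torus over the orbits of this flow.
\end{namedthm}

\begin{namedthm}{Problem III}
Code the Weyl chamber flows on compact quotients by finitely many symbols with local rules.
\end{namedthm}

Mozes \cite{Moz95} found codings by multidimensional shifts of finite type in the $p$-adic setting. Over the reals, Pohl \cite{Poh20} treated products of Schottky surfaces. Kontsevich and Suhov \cite{KoS99} and recently Aggarwal and Andritsch \cite{AA26} used the diagonal action to study the statistics of Klein sails. Markov partitions for algebraic $\ZZ^k$-actions are considered in \cite{ES97,WY08}. We know of no earlier Markov coding of the Weyl chamber flow of an irreducible lattice in a real group of higher rank.

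The continued fraction that we use goes back to Minkowski \cite{Min96} and Voronoi \cite{Vor96}. It is a standard tool for computing units, but little is known about which patterns it produces. Karpenkov and Ustinov \cite[Problem~1]{KU17} describe the classification of the finite and the periodic ones as a classical open problem.

\subsection{Discussion of the main results}\label{sec:results}
A \emph{frame} is a tuple $\ell=(\ell_1,\dots,\ell_d)$ of linearly independent linear forms on $\RR^d$. It represents the lattice $\ell(\ZZ^d)$. The frame is \emph{irrational} if no $\ell_k$ vanishes on a nonzero integer vector, which is the case for almost all frames. Invertible diagonal matrices act on frames from the left, and $\GL(d,\ZZ)$ acts from the right. For $s\in\RR_{>0}^d$, the \emph{box} $s$ is the set $\{u: |\ell_ku|\le s_k \text{ for all } k\}$. It is \emph{empty} if its interior contains no nonzero integer vector.

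\begin{definition}[Minkowski--Voronoi continued fraction]
Let $\ell$ be irrational. A nonzero vector $v\in\ZZ^d$, taken up to sign, is a \emph{minimum} if the smallest box containing $v$ is empty. Two distinct minima $v,w$ are \emph{adjacent} if the smallest box containing both is empty. The oriented edge $(v,w)$ gets the label
\[
J(v,w)=\{k: |\ell_kw|<|\ell_kv|\}.
\]
The resulting labelled graph $\cG(\ell)$ is the \emph{continued fraction} of $\ell$.
\end{definition}

This graph contains only integer data, and it does not change when $\ell$ is multiplied by a diagonal matrix. In any graph, $B(v,n)$ denotes the subgraph induced on the vertices at distance at most $n$ from $v$.

\begin{definition}[Tiles and configurations]\label{def:conf}
A \emph{tile} of radius $r$ is a ball $B(v,r)$ in some $\cG(\ell)$, taken modulo $\GL(d,\ZZ)$. A \emph{configuration} is a nonempty connected labelled graph with a map $\sigma\mapsto v_\sigma$ from its vertices to $\ZZ^d/\pm$. It is \emph{$r$-admissible} if, for each vertex $\sigma$, there is an irrational frame $\ell^\sigma$ such that this map sends $B(\sigma,r)$ isomorphically onto the ball $B(v_\sigma,r)$ of $\cG(\ell^\sigma)$.
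\end{definition}

The tiles are the partial quotients of the theory. There are countably many of them, and for $d=2$ they are blocks of ordinary partial quotients. In a configuration the frame $\ell^\sigma$ may change from vertex to vertex. We do not assume that the map $\sigma\mapsto v_\sigma$ is injective, and we assume nothing about the global shape of the graph. Our main result solves Problem~I.

\begin{namedthm}{Theorem A}
For each $d\ge2$ there is $r\ge1$ such that $\ell\mapsto\cG(\ell)$ is a bijection from the irrational frames, modulo diagonal matrices, onto the isomorphism classes of $r$-admissible configurations.

The form $\ell_k$ is, up to a factor, the only nonzero linear form $\varphi$ such that $|\varphi(w)|\le|\varphi(v)|$ for all edges with $k\in J(v,w)$. The ball $B(v,n)$ determines the orbit near $v$ up to an error that is exponentially small in $n$.
\end{namedthm}

The local rule can be checked by solving finitely many linear inequalities with integer coefficients; see Remark~\ref{rem:test}. Call a configuration \emph{periodic} if its stabilizer in $\GL(d,\ZZ)$ has finitely many orbits on the vertices.

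\begin{namedthm}{Corollary B}
Let $r$ be as in Theorem~A. An $r$-admissible configuration uses finitely many tiles if and only if it codes a bounded orbit. It is periodic if and only if it codes the orbit of a full module in a totally real field of degree $d$.

In particular, the conjecture of Cassels--Swinnerton-Dyer and Margulis that bounded orbits are compact for $d\ge3$ is equivalent to the statement that every $r$-admissible configuration with finitely many tiles is periodic.
\end{namedthm}

For this conjecture see \cite{CS55,Mar00}; its case $d=3$ implies Littlewood's conjecture. Criteria for boundedness and periodicity of the continued fraction of a \emph{given} lattice are known for Klein sails \cite{Ger05,GL06}. The new point here is that no lattice has to be given. For instance, a periodic pattern comes from a number field as soon as it passes a local test at each of its finitely many vertex orbits. This characterizes the periodic objects in the problem from \cite{KU17}, although it does not list them.

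We turn to Problem~II. If we choose a basis of $\ZZ^d$ at each minimum, then the edges of $\cG(\ell)$ carry toral automorphisms. We obtain a mapping family in the sense of \cite{AF05,ABMST25}, indexed by $\cG(\ell)$ instead of $\ZZ$. The next theorem is stated with all its tori identified.

\begin{namedthm}{Theorem C}
For each $d\ge2$ there is $r\ge1$ with the following property. For every irrational frame $\ell$ there are $\ZZ^d$-invariant topological partitions $\cP_v$ of $\RR^d$, indexed by the minima $v$, such that the following assertions hold.
\begin{enumerate}[\upshape (i)]
\item Each atom of $\cP_v$ is the interior of a finite union of parallelepipeds with faces parallel to the hyperplanes $\ker\ell_k$, and $\ell_k$ varies on it by at most $3d|\ell_kv|$. The atoms project injectively to $\TT^d$ and form a finite topological partition of $\TT^d$.
\item If atoms $Q_v\in\cP_v$ satisfy $\bigcap_{w\in B(v,r)}Q_w\ne\emptyset$ for all $v$, then each finite subfamily has nonempty intersection, and $\bigcap_v\overline{Q_v}$ is a single point.
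\item Each point of $\RR^d$ arises from at least one and at most $2^d$ such families, and almost each point arises from exactly one.
\end{enumerate}
\end{namedthm}

Assertion (ii) says that the partitions are Markov and generating. With one-dimensional time, atoms like these are already impossible for hyperbolic automorphisms of $\TT^3$ \cite{Bow78}. They exist here because each of the $d$ families of faces is contracted by its own direction of the flow. As the index sets differ, Theorem~C does not contain the results of \cite{ABMST25}. It is their counterpart for the full flow, valid for every irrational frame in every dimension.

For Problem~III, let $G$ be a connected semisimple Lie group with finite center and without compact factors. We call the $A$-orbits in $G/M$ \emph{flats}. Definition~\ref{def:conf} makes sense for any $\Gamma$-equivariant family of graphs, with $\Gamma$ in place of $\GL(d,\ZZ)$.

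\begin{namedthm}{Theorem D}
Let $\Gamma<G$ be a cocompact lattice. There are a discrete $\Gamma$-invariant set $\cN\subset G/M$, a $\Gamma$-equivariant family of connected graphs $\cG(x)$ with vertices in $\cN$, indexed by the flats $x$, and $r\ge1$, such that the following assertions hold.
\begin{enumerate}[\upshape (i)]
\item There are finitely many tiles of radius $r$.
\item There is an equivariant H\"older continuous map $\pi$ from the $r$-admissible configurations onto the flats, with $\pi(\cG(x))=x$. Each configuration lies at Hausdorff distance at most $1$ from its image.
\item For $x$ outside a meagre set of measure zero, $\cG(x)$ is the only preimage of $x$.
\end{enumerate}
\end{namedthm}

The group $A$ acts on the pairs formed by a configuration and a point of its flat. Modulo $\Gamma$, this is an almost one-to-one extension of the Weyl chamber flow.

\subsection{Outline}
Our proofs follow the principle, due to Walters for subshifts \cite{Wal78}, that shadowing is the source of the finite type property. Section~\ref{sec:shadow} provides a shadowing result for flats. It is in the tradition of the closing lemma of Katok and Spatzier \cite{KS94} and of the local-to-global principle of Kapovich, Leeb, and Porti \cite{KLP14}. Section~\ref{sec:MV} contains the arithmetic part, namely estimates that hold uniformly in the cusp, and the proofs of Theorem~A and Corollary~B. Theorem~C is proved in Section~\ref{sec:tori}. In Section~\ref{sec:compact} we prove Theorem~D by adapting Bowen's construction of rectangles from pseudo-orbits \cite{Bow75}. Section~\ref{sec:conclude} discusses the limits of the results.

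\section{Shadowing for flats}\label{sec:shadow}

In this section we recall the hyperbolic structure of a Weyl chamber flow and show that an approximate flat is close to a true one. No lattice is involved, so all constants depend only on $G$.

\subsection{Flats and flags}
Let $K<G$ be maximal compact, $A$ a compatible maximal connected split torus, $M$ the centralizer of $A$ in $K$, and $P^\pm=MAN^\pm$ opposite minimal parabolic subgroups. Equip $\cW=G/M$ with a $G$-invariant Riemannian metric for which $\cW\to G/K$ is a Riemannian submersion and $\dist(g,ga)=|a|$ for $a\in A$. Here $|a|$ is the norm of $\log a$. Fix a one-parameter subgroup $(a_t)$ of $A$ such that conjugation by $a_t$ contracts $N^-$ for $t>0$.

A point $g\in\cW$ has two flags $g^\pm=gP^\pm\in\cF^\pm=G/P^\pm$. They depend only on the flat $x=gA$, so we also write $x^\pm$. Let $d_g$ be the image under $g$ of a fixed $K$-invariant Riemannian metric on $\cF^\pm$. We use the following standard facts, in which $C,c,\eta_0$ are positive constants.

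\begin{enumerate}[\upshape (G1)]
\item Each pair of flags within $d_g$-distance $\eta_0$ of $(g^+,g^-)$ belongs to a unique flat. For a flat $x$, the numbers $\dist(g,x)$ and $\max_\pm d_g(x^\pm,g^\pm)$ agree up to a factor $C$ whenever one of them is at most $\eta_0$.
\item We have $d_h\le e^{C\dist(g,h)}d_g$, and right multiplication by $a\in A$ is $e^{C|a|}$-Lipschitz on $\cW$.
\item For $t\ge0$, we have $d_g\le Ce^{-ct}d_{ga_{\pm t}}$ on the $d_{ga_{\pm t}}$-ball of radius $\eta_0$ around $g^\pm$.
\end{enumerate}

By invariance, these need only be checked at the base point. There (G1) holds because $\cW\to\cF^+\times\cF^-$ is a submersion whose fibers are the flats, and (G3) is the contraction of $N^\mp$. From (G1) and (G3) we obtain $\eta_1>0$ such that, after enlarging $C$,
\begin{equation}\label{eq:exp}
\dist(ga_t,x)\le\eta_1\ \text{ and }\ \dist(ga_{-t},x)\le\eta_1\quad\Longrightarrow\quad\dist(g,x)\le Ce^{-ct}.
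\end{equation}
In particular, two flats at Hausdorff distance at most $\eta_1$ coincide.

\subsection{Approximate flats}

\begin{proposition}\label{prop:shadow}
There are $R\ge4$ and $\eps_0>0$ with the following property. Let $\eps\le\eps_0$, let $(Y,\rho)$ be a nonempty pseudometric space, and let $y\mapsto g_y$ be a map from $Y$ to $\cW$ such that:
\begin{enumerate}[\upshape (F1)]
\item if $\rho(y,y')\le4$, then $\dist(g_{y'},g_yA)\le\eps$;
\item for $y\in Y$ and $|a|\le R$ there is $y'$ with $\rho(y,y')\le1$ and $\dist(g_{y'},g_ya)\le\eps$;
\item if $\rho(y,y')\le4$ and $\dist(g_y,g_{y'})\le R$, then $\rho(y,y')\le1$;
\item any two points are joined by a finite chain in which consecutive points $y,y'$ are \emph{linked}, meaning that $\rho(y,y')\le1$ and $\dist(g_y,g_{y'})\le1$.
\end{enumerate}
Then there is a flat $x$ at Hausdorff distance $O(\eps)$ from $\{g_y:y\in Y\}$, and
\begin{equation}\label{eq:qi}
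\rho(y,y')\le\dist(g_y,g_{y'})+2\qquad(y,y'\in Y).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$ such that $\theta=Ce^{-ct}$ satisfies $\theta\le\frac13$ and $2\theta e^C\le\frac12$. Put $a=a_t$ and $R=|a|+4$. We take $\eps_0$ small in terms of these data.

\emph{Step 1: limit flags.} For each $y$, choose $y^*$ by (F2) with $g_{y^*}$ within $\eps$ of $g_ya$. Let $D(y)\subset\cF^+$ be the closed $d_{g_y}$-ball of radius $C\eps$ around $g_y^+$. By (G1) and (G2), $D(y^*)$ lies in the $d_{g_ya}$-ball of radius $3C\eps$ around $g_y^+$. So (G3) gives $D(y^*)\subset D(y)$, and $d_{g_y}\le\frac23d_{g_{y^*}}$ on $D(y^*)$. The sets $D(y),D(y^*),D(y^{**}),\dots$ therefore shrink to a flag $\xi(y)$, and $\xi(y^*)=\xi(y)$.

\emph{Step 2: the limit is constant.} Let $\Delta<\infty$ be the supremum of $d_{g_{y}}(\xi(y),\xi(z))$ over linked pairs $y,z$. Take such a pair. By (F1), $g_z$ is within $\eps$ of $g_yb$ for some $b\in A$ with $|b|\le1+\eps$. Hence $g_{z^*}$ is within $O(\eps)$ of $g_{y^*}b$. By (F2) there is $q$ with $\rho(q,y^*)\le1$ and $g_q$ within $\eps$ of $g_{y^*}b^{1/2}$. Then $g_q$ is within $\frac12+O(\eps)$ of both $g_{y^*}$ and $g_{z^*}$. Passing through $y^*,y,z$, we see that $\rho(q,z^*)\le4$. By (F3), $q$ is linked to both $y^*$ and $z^*$, and so
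\[
d_{g_q}(\xi(y),\xi(z))=d_{g_q}(\xi(y^*),\xi(z^*))\le2\Delta.
\]
Both flags are within $O(\eps)$ of $g_y^+$ for $d_{g_ya}$, and $\dist(g_q,g_ya)\le1$. Thus (G2) and (G3) yield $d_{g_y}(\xi(y),\xi(z))\le2\theta e^C\Delta\le\Delta/2$. It follows that $\Delta=0$, and $\xi$ is constant by (F4).

The same argument with $a^{-1}$ gives a flag in $\cF^-$. By (G1), the two flags define a flat $x$ with $\dist(g_y,x)=O(\eps)$ for all $y$. By (F2), a point of $x$ at distance less than $1$ from some $g_y$ is within $O(\eps)$ of some $g_{y'}$. The set of these points is therefore open and closed, so it is all of $x$.

\emph{Step 3: proof of \eqref{eq:qi}.} For $p\in x$, let $Y_p=\{y:\dist(g_y,p)\le1\}$. Consider finitely many points $p$ at mutual distances at most $2$. By (F3), the relation $\rho\le1$ is an equivalence relation on the union of their sets $Y_p$. By (F2), each class meets each of these sets. So the classes of the $Y_p$ are the fibers of a covering space of $x$. This covering is connected by (F4), and $x$ is simply connected, so it has one sheet. Hence $\rho\le1$ on $Y_p\cup Y_{p'}$ whenever $\dist(p,p')\le2$. Now join the points of $x$ nearest to $g_y$ and $g_{y'}$ by a segment, and cut it into at most $\dist(g_y,g_{y'})+2$ pieces of length at most~$1$.
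\end{proof}

\section{The Minkowski--Voronoi continued fraction}\label{sec:MV}

This section proves Theorem~A. In Section~\ref{sec:cells} we view $\cG(\ell)$ as the adjacency graph of a covering of the flat by cells. In Section~\ref{sec:two} we show that a large ball of $\cG(\ell)$ determines $\ell$ approximately, and that approximate knowledge of $\ell$ determines a small ball exactly. The cells can be arbitrarily large, and it is essential that both statements hold on entire cells, with constants that depend only on $d$.

\subsection{Cells and chains}\label{sec:cells}
Fix a frame $\ell$. We write $|u|_k=|\ell_ku|$ and $|u|=(|u|_1,\dots,|u|_d)$, and we compare boxes coordinatewise. Put
\[
\|u\|_s=\max_k|u|_k/s_k,\qquad m(s)=\min_{u\in\ZZ^d\setminus\{0\}}\|u\|_s .
\]
The box $s$ is empty if $m(s)\ge1$, and we call it \emph{tight} if $m(s)=1$. A nonzero integer vector $v$ is \emph{shortest} at $s$ if $\|v\|_s=m(s)$. For $L\ge1$, let
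\[
\Omega_L(v)=\{s:\|v\|_s\le L\,m(s)\}.
\]
The set $\Omega_1(v)$ is the \emph{cell} of $v$. The cells are closed, invariant under scaling, and form a locally finite cover of $\RR_{>0}^d$.

Suppose that all $|v|_k$ are nonzero and that $s\in\Omega_L(v)$. We can scale $s$ so that $\|v\|_s=1$ and then shrink it to $|v|$ without leaving $\Omega_L(v)$. Thus $\Omega_L(v)$, if nonempty, is connected and contains $|v|$.

If $\ell$ is irrational, then the minima are the vectors with nonempty cell, and two minima are adjacent exactly when their cells meet. A tight box containing $v$ satisfies $s\ge|v|$ and has bounded volume by Minkowski's theorem. So the cells are compact modulo scaling, and $\cG(\ell)$ is locally finite. It is connected since $\RR_{>0}^d$ is. Set
\[
\nu(L)=(2L+1)^d .
\]

\begin{lemma}\label{lem:count}
Let $\ell$ be irrational. At most $\nu(L)$ integer vectors satisfy $\|u\|_s\le L\,m(s)$. Any two minima among them are at distance at most $\nu(L)$ in $\cG(\ell)$.
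\end{lemma}

\begin{proof}
The open balls of radius $m(s)/2$ around these vectors are disjoint, and comparing volumes gives the first claim. Scale $s$ so that $m(s)=1/L$, and let $v,w$ be minima in the box $s$. The boxes $s'\le s$ that contain $v$ or $w$ form a connected set, which contains $|v|$ and $|w|$. A shortest vector at such an $s'$ lies in $s'$, hence in $s$. So this connected set is covered by the cells of at most $\nu(L)$ minima, which gives a path from $v$ to $w$.
\end{proof}

We next recall the chains of best approximations used by Voronoi. Let $\ell$ be irrational and fix $k$. For a tuple $H=(H_j)_{j\ne k}$ of positive numbers, let $w(H)$ be the nonzero integer vector with $|w|_j\le H_j$ for $j\ne k$ and with least $|w|_k$. It exists by Minkowski's theorem and is unique up to sign. The box $s(H)$ with sides $H_j$ and $|w(H)|_k$ is tight and contains $w(H)$. Every minimum $v$ equals $w(H)$ for $H=(|v|_j)_{j\ne k}$.

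\begin{lemma}\label{lem:chain}
If $H$ increases continuously and $\prod_jH_j\to\infty$, then $w(H)$ runs through an infinite path of $\cG(\ell)$, and $k$ belongs to the label of each edge of this path. Along the path, $|w|_k$ is at least halved every $\nu(2)$ steps.
\end{lemma}

\begin{proof}
The numbers $|w(H)|_k$ are positive and decrease to $0$ by Minkowski's theorem, through a discrete sequence of jumps. Suppose that $w$ is replaced by $w'$ at the parameter $H$. The box with sides $H_j$ and $|w|_k$ contains both vectors. It is empty, because an interior point would have replaced $w$ earlier. So $w$ and $w'$ are adjacent.

Consider consecutive vertices $w_0,\dots,w_n=w(H)$ with $|w_n|_k\ge|w_0|_k/2$. They lie in the box $2s(H)$, so $n<\nu(2)$ by Lemma~\ref{lem:count}.
\end{proof}

\subsection{Expansivity and stability}\label{sec:two}
We say that a tuple $\ell'$ of $d$ linear forms is \emph{$\eps$-close to $\ell$ at $s$} if
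\[
\ell'_k=c_k\Big(\ell_k+\sum_{j\ne k}h_{kj}\ell_j\Big),\qquad c_k\ne0,\qquad\sum_{j\ne k}|h_{kj}|s_j\le\eps s_k\qquad(1\le k\le d).
\]
The coefficients $c_k$ and $h_{kj}$ do not depend on $s$. For $\eps<1$, the tuple $\ell'$ is then a frame.

\begin{lemma}[Expansivity]\label{lem:expans}
Let $v$ be a minimum of an irrational frame $\ell$, and let $L\ge4d$. Suppose that nonzero linear forms $\ell'_1,\dots,\ell'_d$ satisfy $|\ell'_kw'|\le|\ell'_kw|$ whenever $(w,w')$ is an edge of $B(v,\nu(L))$ with $k\in J(w,w')$. Then $\ell'$ is $(4d/L)$-close to $\ell$ on the whole cell of $v$.
\end{lemma}

\begin{proof}
Let $s$ be a tight box in the cell of $v$. Fix $k$, write $\ell'_k=\sum_i\gamma_i\ell_i$, and put $\mu=\sum_i|\gamma_i|s_i>0$. Then $|\ell'_kv|\le\mu$.

Fix $j\ne k$. Start from $H=(s_i)_{i\ne k}$ and increase only $H_j$. The initial vector $w(H)$ lies in $s$, so it is either $v$ or a neighbor of $v$ with smaller $k$-th coordinate. Follow the path of Lemma~\ref{lem:chain} up to the first vertex $w$ with $|w|_j>Ls_j$. All earlier vertices lie in $Ls$, so we reach $w$ from $v$ in at most $\nu(L)$ steps. Each step has $k$ in its label, hence $|\ell'_kw|\le|\ell'_kv|\le\mu$. Since $|w|_i\le s_i$ for $i\ne j$, we obtain
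\[
L|\gamma_j|s_j\le|\gamma_j|\,|w|_j\le|\ell'_kw|+\sum_{i\ne j}|\gamma_i|s_i\le2\mu .
\]
Therefore $\sum_{j\ne k}|\gamma_j|s_j\le2d\mu/L\le\mu/2$ and $|\gamma_k|s_k\ge\mu/2$. The lemma follows.
\end{proof}

In the next lemma, $\ell'$ need not be irrational.

\begin{lemma}[Stability]\label{lem:stable}
Let $v$ be a minimum of an irrational frame $\ell$. Suppose that $\ell'$ is $\frac15$-close to $\ell$ on the cells of all vertices of $B(v,\nu(4))$. Then $\ell'_kv\ne0$ for all $k$, and the $\ell'$-cell of $v$ is nonempty. The other vectors whose $\ell'$-cells meet it are exactly the neighbors $w$ of $v$ in $\cG(\ell)$, and $|\ell'_kw|<|\ell'_kv|$ holds if and only if $k\in J(v,w)$.
\end{lemma}

\begin{proof}
We may assume that all $c_k$ equal $1$. Objects defined by $\ell'$ carry a prime. At a box $s$ where $\ell'$ is $\frac15$-close to $\ell$, we have
\begin{equation}\label{eq:close}
|\ell'_ku-\ell_ku|\le\tfrac15s_k\|u\|_s,\qquad\tfrac45\|u\|_s\le\|u\|'_s\le\tfrac65\|u\|_s .
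\end{equation}
By Lemma~\ref{lem:count}, this holds on $\Omega_2(v)$.

\emph{Step 1: comparisons are preserved.} Let $s\in\Omega_2(v)$ be tight, and let $u$ be an integer vector with $0<\|u\|_s\le4$. Fix $k$, and obtain $\tilde s$ from $s$ by replacing $s_k$ with $\min(s_k,|u|_k)$. A shortest vector $w$ at $\tilde s$ satisfies
\[
\|w\|_s\le\|w\|_{\tilde s}\le\|u\|_{\tilde s}\le4 .
\]
So $w\in B(v,\nu(4))$, and \eqref{eq:close} holds at $\tilde s$. It gives $|\ell'_ku-\ell_ku|\le\frac45|u|_k$. Thus $\ell'_ku$ and $\ell_ku$ are nonzero and have the same sign. Apply this to $u_1+u_2$ and $u_1-u_2$. We find that, for integer vectors with $\|u_1\|_s,\|u_2\|_s\le2$,
\begin{equation}\label{eq:order}
|u_1|_k<|u_2|_k\iff|u_1|'_k<|u_2|'_k .
\end{equation}

\emph{Step 2: no neighbor is lost.} Let $w$ be $v$ or a neighbor of $v$. Put $s=\max(|v|,|w|)$, which is tight, and $s'=\max(|v|',|w|')\le\frac65s$. A nonzero integer vector $u$ in the interior of the $\ell'$-box $s'$ would have $\|u\|_s<\frac32$ by \eqref{eq:close}. By \eqref{eq:order} it would lie in the interior of $s$, which is impossible. So $v$ and $w$ are both $\ell'$-shortest at $s'$. The claim on the labels is an instance of \eqref{eq:order}.

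\emph{Step 3: no neighbor is gained.} The cell $\Omega'_1(v)$ is connected and contains $|v|'$, which belongs to $\Omega_2(v)$ by \eqref{eq:close}. Again by \eqref{eq:close}, the set $\Omega'_1(v)\cap\Omega_2(v)$ is contained in $\Omega_{3/2}(v)$. It is thus open and closed in $\Omega'_1(v)$, so $\Omega'_1(v)\subset\Omega_2(v)$.

Let $v$ and $w$ be $\ell'$-shortest at $s$, scaled so that $m(s)=1$. Then $\|v\|_s,\|w\|_s\le\frac32$. By \eqref{eq:order}, a nonzero integer vector in the interior of the box $\max(|v|,|w|)$ would be $\ell'$-shorter at $s$ than $v$ and $w$. So this box is empty, and $w$ is $v$ or a neighbor of $v$.
\end{proof}

\subsection{The Markov property}
Let $G=\SL(d,\RR)$. A frame $\ell$ and a box $s$ define a point $[\ell,s]\in\cW$, namely the inverse of the matrix with rows $\ell_k/s_k$, taken modulo scalars and changes of sign of the columns. As $s$ varies, this point describes a flat $x_\ell$. In this way the flats correspond to the frames modulo diagonal matrices.

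If $\ell'$ is $\eps$-close to $\ell$ at $s$ and $\eps$ is small, then $[\ell',(|c_k|s_k)_k]$ is within $O(\eps)$ of $[\ell,s]$. Conversely, if $\dist([\ell,s],x_{\ell'})\le\eps$, then $\ell'$ is $O(\eps)$-close to $\ell$ at $s$. Moreover, two points at bounded distance in $\cW$ define norms that are proportional up to a bounded factor.

\begin{proof}[Proof of Theorem~A]
Let $R$ be as in Proposition~\ref{prop:shadow}. We choose in turn a large integer $n_0$, a small $\eps$, and a large $r$, each depending only on $d$ and on the earlier choices. Consider an $r$-admissible configuration with local frames $\ell^\sigma$. If $\tau$ and $\tau'$ lie in $B(\sigma,4n_0)$, then $\cG(\ell^\sigma)$ and $\cG(\ell^\tau)$ have the same ball of radius $r-8n_0$ around $v_{\tau'}$. Lemma~\ref{lem:expans} shows that
\begin{equation}\label{eq:charts}
\ell^\tau\text{ is $\eps$-close to $\ell^\sigma$ on the $\ell^\sigma$-cell of }v_{\tau'}\qquad(\tau,\tau'\in B(\sigma,4n_0)).
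\end{equation}

\emph{Step 1: an approximate flat.} Let $Y$ be the set of pairs $y=(\sigma,s)$ with $s\in\Omega_2(v_\sigma)$ for the frame $\ell^\sigma$. Put $g_y=[\ell^\sigma,s]$, and let $\rho$ be the graph distance between the first components, divided by $n_0$. We verify the hypotheses of Proposition~\ref{prop:shadow}, with $O(\eps)$ in place of $\eps$.

If $(\sigma,s)\in Y$, then $s$ lies in the cell of a vertex of $B(v_\sigma,\nu(2))$ by Lemma~\ref{lem:count}. So (F1) follows from \eqref{eq:charts}. By the same formula and the remarks before the proof,
\begin{equation}\label{eq:move}
\begin{gathered}
\text{if $\tau\in B(\sigma,n_0)$ and $v_\tau$ is $\ell^\sigma$-shortest at $s$, then there is}\\
\text{$y=(\tau,s')\in Y$ with $\dist(g_y,[\ell^\sigma,s])=O(\eps)$.}
\end{gathered}
\end{equation}
Let $y=(\sigma,s)$ and $|a|\le R$. A shortest vector at the point $g_ya$ is shortest at $g_y$ up to a factor depending only on $R$. By Lemma~\ref{lem:count} it is of the form $v_\tau$ with $\tau\in B(\sigma,n_0)$, provided that $n_0$ is large. So (F2) follows from \eqref{eq:move}.

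Let $y=(\sigma,s)$ and $y'=(\tau,s')$ be as in (F3). Then $v_\tau$ is a minimum of $\ell^\sigma$, and it is shortest at $g_y$ up to a factor depending only on $R$. By Lemma~\ref{lem:count} it lies in the ball $B(v_\sigma,n_0)$ of $\cG(\ell^\sigma)$. Since the map is injective on $B(\sigma,r)$, we have $\tau\in B(\sigma,n_0)$. This proves (F3).

Finally, each set $\Omega_2(v_\sigma)$ is connected, and \eqref{eq:move} links the pairs that belong to adjacent vertices. This proves (F4).

\emph{Step 2: the global frame.} Let $x_\ell$ be the flat given by Proposition~\ref{prop:shadow}. By \eqref{eq:move}, the frame $\ell$ is $O(\eps)$-close to $\ell^\sigma$ on all cells of $B(v_\sigma,\nu(4))$. Hence Lemma~\ref{lem:stable} applies at every vertex $\sigma$. It shows that the $\ell$-cell of $v_\sigma$ is nonempty, and that it meets only itself and the $\ell$-cells of the $v_\tau$ with $\tau$ adjacent to $\sigma$. By local finiteness, the union of the $\ell$-cells of all $v_\sigma$ is open and closed. It is therefore all of $\RR_{>0}^d$, and every $\ell$-shortest vector is one of the $v_\sigma$. In particular, no shortest vector has a vanishing coordinate.

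Suppose that $\ell_ku=0$ for a nonzero integer vector $u$. Let $s_k\to0$ and keep the other sides fixed. Then $m(s)\le\|u\|_s$ stays bounded. So the shortest vectors range over a finite set, and their $k$-th coordinates tend to $0$. Eventually these coordinates vanish, a contradiction. Thus $\ell$ is irrational. By Lemma~\ref{lem:stable}, the map $\sigma\mapsto v_\sigma$ is onto $\cG(\ell)$, preserves labels, and is bijective on the neighbors of each vertex.

\emph{Step 3: injectivity.} Let $v_\sigma=v_\tau=v$. The pairs $(\sigma,|\ell^\sigma v|)$ and $(\tau,|\ell^\tau v|)$ belong to $Y$, and both give points within $O(\eps)$ of $[\ell,|\ell v|]$. By \eqref{eq:qi}, we have $\tau\in B(\sigma,3n_0)$, hence $\tau=\sigma$. So the configuration is isomorphic to $\cG(\ell)$.

\emph{Step 4: decoding.} Each $\cG(\ell)$ is admissible by definition. Letting $L\to\infty$ in Lemma~\ref{lem:expans} gives the characterization of $\ell_k$, and therefore the injectivity of the coding.

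Suppose that $\cG(\ell)$ and $\cG(\ell')$ share the ball $B(v,n)$ with $n$ large, and let $s$ be in the cell of $v$. By Lemma~\ref{lem:count}, a move of length $1$ in the flat changes the shortest vector by a bounded graph distance. So there is $t$, proportional to $n$, such that the points $[\ell,s]a_{\pm t}$ lie in cells of $B(v,n/2)$. By Lemma~\ref{lem:expans}, the flat $x_{\ell'}$ passes within $\eta_1$ of both points. Now \eqref{eq:exp} shows that $\dist([\ell,s],x_{\ell'})$ is exponentially small in $n$.
\end{proof}

\begin{remark}[The cross section]
The points $[\ell,|v|]$, with $\ell$ irrational and $v$ a minimum, form a cross section for the flow on the irrational orbits. By Lemmas~\ref{lem:expans} and~\ref{lem:stable}, the coding is a homeomorphism from this section onto the space of admissible configurations with a marked vertex. Crossing an edge $(v,w)$ takes the time $(\log(|w|_k/|v|_k))_k$, read modulo $\RR(1,\dots,1)$. By Step~4 this is a H\"older function of the configuration. It plays the role of the roof function.
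\end{remark}

\begin{remark}[Checking the rule]\label{rem:test}
Put $r'=r+\nu(4)+\nu(20d)$. For a vertex $\sigma$ of a locally finite configuration, consider the inequalities $|\ell_kv_{\tau'}|<|\ell_kv_\tau|$, where $(\tau,\tau')$ runs over the edges of $B(\sigma,r')$ with $k$ in their label. For each $k$ they define a finite union of open rational polyhedral cones. Test whether they have a solution. If so, choose any irrational frame with algebraic coefficients that solves them, compute its ball $B(v_\sigma,r)$, and compare it with $B(\sigma,r)$.

A configuration that passes this test at each vertex is $r$-admissible. Conversely, by Lemmas~\ref{lem:expans} and~\ref{lem:stable}, a continued fraction passes it whichever solution is chosen.
\end{remark}

\begin{proof}[Proof of Corollary~B]
By Theorem~A, the configuration is some $\cG(\ell)$. Put $N(v)=\prod_k|v|_k/|\det\ell|$. By Mahler's criterion, the orbit is bounded if and only if $N$ is bounded away from $0$ on the nonzero integer vectors, or equivalently on the minima. Note that bounded orbits are irrational.

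If two frames share the tile at $v$, then they are $\frac15$-close at $|v|$ by Lemma~\ref{lem:expans}, so their values $N(v)$ agree up to a constant factor. Hence a configuration with finitely many tiles codes a bounded orbit.

Conversely, let the orbit be bounded. By Minkowski's theorem, there is a constant $L$ such that each tight box containing a minimum $v$ lies in $L|v|$. So $B(v,r)$ lies in the box $L^r|v|$. The lattices obtained by rescaling the boxes $|v|$ to the unit cube form a relatively compact set. In suitable bases, the vectors of $B(v,r)$ thus have bounded integer coordinates, and there are finitely many tiles.

By Theorem~A, the stabilizer of $\cG(\ell)$ is the stabilizer of the flat $x_\ell$. It permutes the cells, which form a locally finite cover of $x_\ell$ by compact sets. So $\cG(\ell)$ is periodic if and only if the orbit is compact. It is classical that the compact orbits are those of the full modules in totally real fields of degree $d$; see \cite{LW01}.
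\end{proof}

\section{Polyhedral Markov partitions of the torus}\label{sec:tori}

We now prove Theorem~C. Fix an irrational frame $\ell$ and use it as a coordinate system, so that $u_k=\ell_ku$. The atoms are defined in Section~\ref{sec:atoms} by recording the lattice points near a given point, and the Markov property is verified in Section~\ref{sec:torusmarkov}.

\subsection{The atoms}\label{sec:atoms}
In the cusp, the short vectors may span a proper subspace. The following lemma lets us leave this subspace within a bounded distance in $\cG(\ell)$. Put $L_0=(2d)^{d-1}$.

\begin{lemma}\label{lem:thick}
For each minimum $v$ and each $k$, there is a box $b\ge|v|$ with $b_k=|v|_k$ and $m(b)\ge1/L_0$ that contains $d$ linearly independent integer vectors.
\end{lemma}

\begin{proof}
Start with $b=|v|$. Suppose that $b\ge|v|$, $b_k=|v|_k$, $m(b)\ge1/L$, and that the integer vectors in $b$ span a subspace $P$ of dimension $n<d$. Rescale the coordinates so that $b$ is the unit cube.

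Choose $n-1$ coordinates that give a maximal minor of a basis of $P\cap\{u_k=0\}$. By Cramer's rule, the maximum norm on this subspace is at most $n-1$ times the largest of these coordinates. Add $k$ to them to get a set $I$. Writing $u\in P$ as $(u_k/v_k)v$ plus an element of $P\cap\{u_k=0\}$, we obtain
\begin{equation}\label{eq:minor}
\|u\|_b\le2d\max_{i\in I}|u_i|\qquad(u\in P).
\end{equation}
Now enlarge the sides outside $I$ by a common factor. By Minkowski's theorem, infinitely many integer vectors enter the box, and by \eqref{eq:minor} only finitely many of them lie in $P$. Stop at the first box $b'$ that contains an integer vector outside $P$. The integer vectors in the interior of $b'$ lie in $P$, so \eqref{eq:minor} gives $m(b')\ge1/(2dL)$. The dimension of the span has increased, and we conclude after at most $d-1$ steps.
\end{proof}

Let $\lambda=2dL_0$. For a minimum $v$, let $U_v$ be the union of the interiors of the boxes $\lambda s$, where $s$ runs over the maximal empty boxes containing $v$. Each face of such a box contains $v$ or a neighbor of $v$, up to sign, so there are finitely many of them. Every tight box containing $v$ lies in one of them.

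Call $z\in\RR^d$ \emph{generic} if $z_k\ne p_k$ for all $p\in\ZZ^d$ and all $k$. The \emph{mark} of a generic point $z$ at $v$ is
\[
\mu_v(z)=\big\{\big(p,(\operatorname{sign}(z_k-p_k))_k\big):\ p\in\ZZ^d,\ z-p\in U_v\big\}.
\]
On a bounded set, $\mu_v(z)$ is determined by the signs of finitely many numbers $z_k-p_k$ with $p\in\ZZ^d$. The atoms of $\cP_v$ are the interiors of the closures of the nonempty level sets of $(\mu_w)_{w\in B(v,\nu(L_0))}$.

\begin{proof}[Proof of Theorem~C\,{\upshape(i)}]
Fix $v$ and $k$, and take $b$ from Lemma~\ref{lem:thick}. A shortest vector $w$ at $b$ lies in $B(v,\nu(L_0))$, and $U_w$ contains the interior of $2db$. Every translate of the box $\frac d2b$ contains an integer vector. So for generic $z$ there are $p,p'\in\ZZ^d$ with
\[
z-p,\ z-p'\in U_w,\qquad p_k<z_k<p'_k,\qquad p'_k-p_k\le3d|v|_k .
\]
Every point with the same mark at $w$ also has its $k$-th coordinate between $p_k$ and $p'_k$. This gives the bound on the atoms, which are therefore bounded and polyhedral. The mark $\mu_w(z)$ is finite and nonempty, so it changes under each nonzero integer translation. Hence the atoms project injectively. Finitely many of them meet a bounded fundamental domain.
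\end{proof}

\subsection{Local compatibility implies global compatibility}\label{sec:torusmarkov}

\begin{proof}[Proof of Theorem~C\,{\upshape(ii)} and {\upshape(iii)}]
For each $v$, choose a generic point $z^v\in\bigcap_{w\in B(v,r)}Q_w$. Put $n=\nu(4)$. By Lemma~\ref{lem:chain}, each minimum $w$ is within distance $i\nu(2)$ of a minimum $w'$ with $|w'|_k\le2^{-i}|w|_k$. So by (i), given $\eps>0$, we can choose $r$ such that
\begin{equation}\label{eq:zz}
|z^v_k-z^{v'}_k|\le\eps|w|_k\qquad(v',w\in B(v,n)).
\end{equation}
We also take $r\ge\max(n,\nu(L_0))$.

\emph{Step 1: the limit point.} Fix $k$ and $H$. By \eqref{eq:zz} and Lemma~\ref{lem:chain}, the number $z_k^{w(tH)}$ converges as $t\to\infty$, and the limit is within $2\nu(2)\eps|w(H)|_k$ of $z_k^{w(H)}$. If $H\le H'\le2H$, then $w(H)$ and $w(H')$ both lie in $2s(H)$, so they are at distance at most $\nu(2)$. Applying this to $tH$ and $tH'$, we see from \eqref{eq:zz} that the limit does not depend on $H$. Call it $z_k$. For small $\eps$, the point $z$ obtained in this way satisfies
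\begin{equation}\label{eq:z}
|z_k-z^v_k|\le\tfrac14|w|_k\qquad(w\in B(v,n)).
\end{equation}

\emph{Step 2: signs.} We claim that there are signs $e_1,\dots,e_d$ with the following property. Let $s$ be a tight box containing $v$, and let $p\in\ZZ^d$ satisfy $z-p\in3\lambda s$. Then $z^v_k-p_k$ has the sign of $z_k-p_k$ if this number is nonzero, and the sign $e_k$ otherwise.

Fix $k$. Call $H$ \emph{large} if $|z_j-p_j|\le\frac34\lambda H_j$ for all $j\ne k$. By \eqref{eq:z},
\begin{equation}\label{eq:seen}
H\text{ large and }|z_k-p_k|<\tfrac12|w(H)|_k\quad\Longrightarrow\quad z^{w(H)}-p\in U_{w(H)} .
\end{equation}
In this situation the mark at $w(H)$ records the sign of $z^{w(H)}_k-p_k$. So $z_k^{v'}-p_k$ has the same sign for all $v'\in B(w(H),n)$.

The tuples $H^{(i)}=2^{i+2}(s_j)_{j\ne k}$, $i\ge0$, are large. Put $v^{(-1)}=v$ and $v^{(i)}=w(H^{(i)})$. Consecutive terms of this sequence are at distance at most $n$, by Lemma~\ref{lem:count}. Suppose that $z_k\ne p_k$, and let $i\ge0$ be the first index with $|z_k-p_k|\ge\frac12|v^{(i)}|_k$. By \eqref{eq:seen} at the earlier indices, the sign of $z_k^{v'}-p_k$ is the same for $v'=v^{(-1)},\dots,v^{(i-1)}$. By \eqref{eq:z}, for $v'=v^{(i-1)}$ it is the sign of $z_k-p_k$.

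Suppose now that $z_k=p_k$. By irrationality there is at most one such $p$. Now \eqref{eq:seen} applies to all large $H$. So the sign of $z_k^{w(H)}-p_k$ is the same for $H$ and $H'$ whenever $H$ is large and $H\le H'\le2H$. It is therefore constant on the large $H$, and we call it $e_k$. By \eqref{eq:seen} for $H^{(0)}$, it is also the sign of $z_k^v-p_k$. If there is no such $p$, we let $e_k=1$. The claim is proved.

\emph{Step 3: conclusion.} Let $e$ be the vector with coordinates $e_k$. Fix $v$, a maximal empty box $s$ containing $v$, and a small $t>0$ for which $z+te$ is generic. Let $p\in\ZZ^d$ be such that $z^v-p$ or $z+te-p$ lies in $\lambda s$. Then $z-p\in(\lambda+1)s$. The position of a point relative to the faces and the central hyperplanes of $p+\lambda s$ is decided by comparing its $k$-th coordinate with those of $p$ and $p\pm\lambda w$, where $w$ is an integer vector on the $k$-th face of $s$. Step~2 applies to all these integer vectors. Hence $\mu_v(z+te)=\mu_v(z^v)$.

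For $w\in B(v,\nu(L_0))$, the points $z^v$ and $z^w$ both lie in $Q_w$, so they have the same mark at $w$. It follows that $z+te\in Q_v$ for all small $t>0$. Thus finite subfamilies intersect, and $z\in\bigcap_v\overline{Q_v}$. This is the only point of the intersection, by (i) and since $\inf_v|v|_k=0$ for each $k$.

We have shown that each family is determined by a pair $(z,e)$. Conversely, each pair defines a family, by taking the atoms that contain $z+te$ for small $t$. For generic $z$ this family does not depend on $e$. This proves (iii).
\end{proof}

\section{Compact quotients}\label{sec:compact}

In this section we prove Theorem~D. No arithmetic is available here, and the atoms are defined by set equations on the flag manifolds. Section~\ref{sec:seteq} constructs them, and Section~\ref{sec:proofD} combines them with Proposition~\ref{prop:shadow}.

\subsection{Set equations}\label{sec:seteq}
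We choose in turn $\delta>0$ small in terms of $G$, a number $\eta>0$ much smaller than $\delta$, an $\eta$-dense set $\cN\subset\cW$ that is a finite union of $\Gamma$-orbits, and a large $t$. Let $B^\pm(g,\delta)$ denote the closed $d_g$-ball of radius $\delta$ around $g^\pm$. We describe the construction for the sign $+$; the other sign is symmetric.

Let $g\in\cN$. For $\xi\in B^+(g,2\delta)$, let $h_\xi$ be the point of $gN^-$ with $h_\xi^+=\xi$. It satisfies $h_\xi^-=g^-$ and $\dist(g,h_\xi)=O(\delta)$. A \emph{child} of $g$ is a point $g'\in\cN$ within distance $\eta$ of $h_\xi a_t$ for some $\xi\in B^+(g,\delta)$. From (G1)--(G3) we get the following properties, where $\kappa\to0$ as $t\to\infty$.
\begin{enumerate}[\upshape (C1)]
\item Each point of $B^+(g,\delta)$ is interior to $B^+(g',\delta/2)$ for some child $g'$.
\item For each child $g'$, the set $B^+(g',2\delta)$ lies within $d_g$-distance $\kappa\delta$ of one point of $B^+(g,\delta)$.
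\item For each child $g'$, we have $B^-(g,2\delta)\subset B^-(g',\delta/2)$.
\end{enumerate}

Let $T^+(g)$ be the set of flags $\xi$ for which there is an infinite sequence $g=g_0,g_1,\dots$ of successive children with $\xi\in B^+(g_n,2\delta)$ for all $n$. It is closed, since each point has finitely many children. By (C1) and (C2),
\begin{equation}\label{eq:set}
B^+(g,\delta)\subset T^+(g)\subset B^+(g,(1+\kappa)\delta),\qquad T^+(g)=\bigcup_{g'\text{ child of }g}T^+(g').
\end{equation}
Let $U^+(g)$ be the union of the interiors of the balls $B^+(g',\delta/2)$ over all proper descendants $g'$ of $g$. Put $E^+(g)=T^+(g)\setminus U^+(g)$.

\begin{lemma}\label{lem:null}
For large $t$, the closed sets $E^\pm(g)$ have measure zero.
\end{lemma}

\begin{proof}
Let $\vol_g$ be the volume of $d_g$, and let $\beta\le1$ be the largest of the ratios $\vol_gE^+(g)/\vol_gB^+(g,2\delta)$. By \eqref{eq:set}, $E^+(g)$ is covered by the sets $E^+(g')$ of the children. By (C1) and (C2), we only need children for which $B^+(g',2\delta)$ lies in the shell
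\[
\Sigma=\{\xi:(1-2\kappa)\delta\le d_g(\xi,g^+)\le(1+3\kappa)\delta\}.
\]
Let $g'$ be within $\eta$ of $h_\xi a_t$. Each $\zeta\in B^+(g',2\delta)$ has the form $(h_\xi a_tn)^+$ with $n\in N^-$ of size $O(\delta)$, and then $h_\zeta a_t=h_\xi a_tn$. This has two consequences.

First, $g'$ is within distance $1$ of $h_\zeta a_t$. So each flag $\zeta$ lies in a bounded number of the balls $B^+(g',2\delta)$. Second, both $\vol_g$ and $\vol_{g'}$ are comparable to multiples of the Haar measure in the coordinate $n$, because conjugation by $a_t$ has constant Jacobian on $N^-$. So $\vol_gE^+(g')\le C'\beta\vol_gB^+(g',2\delta)$. Neither bound depends on $t$.

Summing over the children, we get $\vol_gE^+(g)\le C''\beta\vol_g\Sigma$ with $C''$ independent of $t$. As $\vol_g\Sigma\to0$ for $t\to\infty$, we obtain $\beta\le\beta/2$ for large $t$, so $\beta=0$.
\end{proof}

\subsection{The coding}\label{sec:proofD}
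For a flat $x$, put
\[
S(x)=\{g\in\cN:\ x^+\in T^+(g),\ x^-\in T^-(g)\}.
\]
By \eqref{eq:set} and (G1), this set contains all points of $\cN$ within distance $\eta$ of $x$. It lies within distance $O(\delta)\le\frac1{10}$ of $x$. Let $\cG(x)$ be the graph on $S(x)$ that joins points at distance at most $\frac12$. By subdividing segments of $x$, we see that the graph distance between $g,g'\in S(x)$ is at most $4\dist(g,g')+2$.

\begin{proof}[Proof of Theorem~D]
Assertion (i) holds for every $r$, since $\cN$ is locally finite and consists of finitely many $\Gamma$-orbits.

\emph{Step 1: the map $\pi$.} Suppose that $S(x)$ and $S(x')$ agree within distance $n$ of a point $h\in x$. Then $x'$ passes within $\eta_1$ of each point of $x$ at distance at most $n-1$ from $h$. By \eqref{eq:exp},
\begin{equation}\label{eq:expS}
\dist(h,x')\text{ is exponentially small in }n.
\end{equation}
Let $R_0\ge1$ bound the distance from a point of $\cN$ to its children of either sign. Choose $\eps$ small in terms of all previous data, and then $r$ large. Consider an $r$-admissible configuration $\sigma\mapsto g_\sigma$, with local flats $x_\sigma$.

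Let $Y$ be the set of pairs $y=(\sigma,h)$ with $h\in x_\sigma$ and $\dist(h,g_\sigma)\le\frac14$. Put $g_y=h$, and let $\rho$ be the graph distance divided by $4R+6$. Then (F1) follows from \eqref{eq:expS}. For (F2), take a vertex $\tau$ near $\sigma$ with $g_\tau$ within $\eta$ of $ha$, and use \eqref{eq:expS} to find a point of $x_\tau$ within $\eps$ of $ha$. Property (F3) follows from the bound on the graph distance in $\cG(x_\sigma)$. Property (F4) holds since $\frac14+\frac12+\frac14=1$.

Proposition~\ref{prop:shadow} now gives a flat $x$, which lies at Hausdorff distance $O(\delta)$ from the image $S$ of the configuration. By \eqref{eq:exp}, there is only one such flat, and we define it to be the value of $\pi$. Clearly $\pi$ is equivariant and $\pi(\cG(x))=x$. The argument for \eqref{eq:expS} shows that $\pi$ is H\"older continuous, in the sense that agreement within distance $n$ of a point gives flats that are exponentially close there. This proves (ii).

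By \eqref{eq:qi}, vertices whose images are within distance $2R_0$ of each other are at graph distance at most $r$. So the configuration is embedded, and it is the graph on $S$ that joins points at distance at most $\frac12$. We may thus write $x_g$ for the local flat at $g\in S$. For $g\in S$ and $g'\in\cN$ with $\dist(g,g')\le2R_0$, we have
\begin{equation}\label{eq:local}
g'\in S\iff g'\in S(x_g),\qquad d_{g'}(x_g^\pm,x^\pm)\le\delta/4 .
\end{equation}
The second part follows from (G1), (G2), and the choice of $\eps$.

\emph{Step 2: $S\subset S(x)$.} Let $g\in S$. By \eqref{eq:set}, there is a child $g_1$ with $x_g^+\in T^+(g_1)$. By (C3), we also have $x_g^-\in T^-(g_1)$. So $g_1\in S$ by \eqref{eq:local}. Repeating this, we find successive children $g_n\in S$. By \eqref{eq:set} and \eqref{eq:local}, $x^+\in B^+(g_n,2\delta)$ for all $n$, so $x^+\in T^+(g)$. In the same way, $x^-\in T^-(g)$.

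\emph{Step 3: $S(x)\subset S$ for typical $x$.} Assume that $x^\pm\notin E^\pm(g)$ for all $g\in\cN$. By Lemma~\ref{lem:null}, this excludes a meagre set of measure zero. Let $g\in S(x)$. Then $x^+\in U^+(g)$, so there are successive children $g=g_0,g_1,\dots,g_n$, with $n\ge1$, such that $x^+\in B^+(g_n,\delta/2)$. By (C3), $x^-\in B^-(g_i,\delta/2)$ for $1\le i\le n$.

The point $g_n$ is close to $x$, so there is $\tilde g\in S$ within distance $1$ of it. By \eqref{eq:local}, $x_{\tilde g}^\pm\in B^\pm(g_n,\delta)$, and hence $g_n\in S$. Suppose that $g_{i+1}\in S$ with $i\ge1$, and let $x'$ be its local flat. Then
\[
x'^+\in T^+(g_{i+1})\subset T^+(g_i),\qquad x'^-\in B^-(g_i,\delta)\subset T^-(g_i),
\]
so $g_i\in S$. By descending induction, $g_1\in S$. By symmetry, $S$ also contains a child $g_{-1}$ of $g$ for the sign $-$. Both $g_1$ and $g_{-1}$ belong to $S(x_{g_1})$. So \eqref{eq:set} gives $g\in S(x_{g_1})$, and thus $g\in S$. This proves (iii).
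\end{proof}

\section{Concluding remarks}\label{sec:conclude}

We close with a comment on the dimension of time and with two questions.

Multidimensional time cannot be avoided in general. For $d\ge3$, the flow $\operatorname{diag}(e^t,\dots,e^t,e^{-(d-1)t})$ of simultaneous approximation has no closed orbit on the space of lattices. Indeed, a closed orbit would give a matrix in $\GL(d,\ZZ)$ with an eigenvalue greater than $1$ of multiplicity $d-1$. Having no room for a Galois conjugate, this eigenvalue would be a rational unit, which is absurd. So this flow is not a factor of a suspension over any Markov shift that has a periodic point.

The alphabet in Theorem~A is countable, as it is for $d=2$. We have made no attempt to keep the radius small. For $d=2$, radius $1$ suffices.

\begin{openproblem}
What is the smallest radius for which Theorem~A holds when $d=3$?
\end{openproblem}

Theorem~D is weaker than the rank one results of \cite{Bow73,Rat73} in one respect: we do not bound the number of codes of an exceptional flat.

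\begin{openproblem}
Does every compact Weyl chamber flow have a finite-to-one coding by finitely many tiles?
\end{openproblem}

\end{document}
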